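\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ip}{[\tfrac1p]}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\B}[1]{\textup{(B$_{#1}$)}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Pic}{Pic}
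\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheoremstyle{para}{11pt}{3pt}{}{}{\bfseries}{}{.5em}{\thmnumber{#2.}\thmnote{ #3.}}
\theoremstyle{para}
\newtheorem{pp}[thm]{}
\numberwithin{equation}{thm}

\begin{document}

\title{The Bogomolov--Positselski conjecture for $p$-adic function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 12G10; Secondary 12E30, 14F22, 14G45, 20G10.}
\keywords{Absolute Galois group, Brauer group, cohomological dimension, perfectoid ring, radical extension.}

\begin{abstract}
According to a conjecture of Bogomolov and Positselski, adjoining to a field all the roots of all of its elements produces a field of cohomological dimension $\le 1$. We prove this for function fields of $p$-adic curves and for fraction fields of two-dimensional rings such as $\bZ_p[[t]]$ and $\bZ[[t]]$. At the residue characteristic we reach one dimension further, for instance, to $\bZ_p[[x,y]]$ and to $p$-adic affinoid surfaces. We deduce a mixed characteristic counterpart of the freeness theorems of Harbater and Pop, as well as new cases of Serre's Conjecture II in type $E_8$. Wild ramification is handled by means of perfectoid rings.
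\end{abstract}

\maketitle
\tableofcontents

\section{The conjecture of Bogomolov and Positselski}

Bogomolov conjectured in \cite{Bog95} that, for a field containing an algebraically closed subfield, the commutator subgroups of the Sylow subgroups of the absolute Galois group are free. Without enough roots of unity this fails, and Positselski found a formulation that makes sense for every field. Let $K^\rad \subset \overline K$ be generated by the roots, of all orders, of all the elements of a field $K$.

\begin{conj}[\cite{Pos05}]\label{conj}
Every field $K$ satisfies $\cd(K^\rad) \le 1$.
\end{conj}

The difficulty is that one must split Brauer classes over all the finite extensions of $K$, while the radicands have to come from $K$ itself. We settle the conjecture for the two-dimensional fields of $p$-adic geometry. Call a field $k$ \emph{iterated local} if there are fields $k_0, \dotsc, k_n = k$ with $n \ge 0$ such that $k_0$ is finite or separably closed and each $k_i$ with $i > 0$ is complete discretely valued with residue field $k_{i-1}$.

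\begin{thm}[\S\ref{pf-two}]\label{main-two}
Conjecture~\ref{conj} holds for the following fields $K$ and their algebraic extensions:
\begin{enumerate}[label={\upshape(\alph*)}]
\item\label{two-a} fields of transcendence degree $\le 1$ over an iterated local field, for instance, over $\bQ_p$;
\item\label{two-b} fraction fields of two-dimensional, excellent, Henselian, local domains whose residue field is iterated local;
\item\label{two-c} the fraction field of $\cO[[t]]$, where $\cO$ is the ring of integers of a number field.
\end{enumerate}
\end{thm}

Together with known results on embedding problems, this gives an analogue of the conjecture of Shafarevich about the absolute Galois group of $\bQ^{\mathrm{ab}}$.

\begin{thm}[\S\ref{pf-free}]\label{main-free}
Let $k$ be an iterated local field. Let $K$ be either the function field of a curve over $k$, with $k$ infinite, or the fraction field of a two-dimensional, complete, Noetherian, local domain with residue field $k$. The absolute Galois group of $K^\rad$ is a free profinite group.
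\end{thm}

Thus, the absolute Galois group of $\bQ_p(t)$ is an extension of a metabelian group by a free profinite group.

In fact, we only need $\ell$-power roots to treat a prime $\ell$. Let $K_\ell \subset K^\rad$ be generated by all the $\ell$-power roots of all the elements of $K$, and say that $K$ \emph{satisfies} \B{\ell} if
\[
\cd_\ell(K_\ell) \le 1.
\]
We prove that the fields of Theorem~\ref{main-two} satisfy \B{\ell} for every $\ell$. When $\ell$ is the residue characteristic, we can add a dimension and dispense with all assumptions on the residue field.

\begin{thm}[\S\ref{pf-three}]\label{main-three}
Let $R$ be a domain and let $K$ be an extension of $\Frac(R)$ of transcendence degree $e \le 1$. The field $K$ satisfies \B{p} in each of the following cases:
\begin{enumerate}[label={\upshape(\alph*)}]
\item $R$ is complete, Noetherian, and local, of residue characteristic $p$, and $\dim R + e \le 3$;
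\item $R$ is an affinoid algebra over a complete nonarchimedean field of residue characteristic $p$, and $\dim R + e \le 2$.
\end{enumerate}
\end{thm}

If $K$ contains the $p$-power roots of unity, then $K_p/K$ is abelian, so \B{p} implies Bogomolov's original statement at $p$. Theorem~\ref{main-three} gives this, for example, for the field of meromorphic functions on the closed bidisc over $\bC_p$.

The earlier results that are closest to ours are the following.
\begin{enumerate}[label={\upshape(\roman*)}]
\item For global fields, the conjecture follows from class field theory, and for function fields of curves over algebraically closed fields, from Tsen's theorem. Positselski \cite{Pos05} discusses such cases, as well as Henselian discretely valued fields.
\item\label{known-COP} For the fraction field $K$ of a two-dimensional, excellent, \emph{strictly} Henselian, local domain, Colliot-Th\'el\`ene, Ojanguren, and Parimala \cite[\S2]{COP02} proved that $\cd_\ell(K^{\mathrm{ab}}) \le 1$ for the primes $\ell$ \emph{different from the residue characteristic}.
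\item Harbater \cite{Har09} proved that the absolute Galois group of $k((x,y))^{\mathrm{ab}}$ is free when $k$ is separably closed, and Pop \cite{Pop10} extended this to more general two-dimensional strictly Henselian domains of equal characteristic.
\item Quadrelli and Weigel \cite{QW22} proved the variant for maximal pro-$\ell$ Galois groups when these are of elementary type, in particular, finitely generated.
\end{enumerate}
We do not prove Conjecture~\ref{conj} in general: our results do not cover $\bC(x,y)$ or $\bQ(t)$, see also Remark~\ref{limits}.

Away from the residue characteristic, we follow the strategy of \ref{known-COP}: radicals remove ramification, and unramified classes are controlled by a theorem of Artin and Grothendieck. At the residue characteristic, ramification is no longer measured by residues. We use instead that the generic fibre of a perfectoid ring has $p$-cohomological dimension $\le 1$, a result of \v{C}esnavi\v{c}ius \cite[Thm.~4.10]{Ces19} for finite locally constant coefficients and of Bhatt--Scholze \cite[Thm.~11.1]{BS22} in general. In \S\ref{roots} we adapt it to rings generated by radicals. In \S\ref{hens} we apply it to one valuation at a time, and conclude in dimension two by compactness. In \S\ref{three} we apply it to entire rings, and the case of curves serves to extend cohomology classes across the singular points of the generic fibre. For a relative curve, a Mayer--Vietoris boundary class remains. We show that it is the boundary of the Kummer class of a unit, and we remove it by approximating this unit with a rational function.

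Bounds of this kind bear on torsors under $E_8$, see \cite{CGP04} and \cite{CGR06}. We obtain the following cases of Serre's Conjecture~II, in which the point is that $p = 2, 3, 5$ are allowed.

\begin{thm}[\S\ref{pf-E8}]\label{main-E8}
Let $K$ be either the function field of a curve over the maximal unramified extension of $\bQ_p$, or the fraction field of a two-dimensional, excellent, Henselian, local domain of mixed characteristic $(0,p)$ with an algebraically closed residue field. Then $H^1(K, G) = 1$ for every simple $K$-group $G$ of type $E_8$.
\end{thm}

\begin{pp}[Notation and conventions]\label{conv}
Cohomology is \'etale unless indicated otherwise, $\Br(-) = H^2(-, \bG_m)$, and $G_K$ is the absolute Galois group of $K$. Valuations may have any rank. For a ring $T$, we write $T^h$ for its Henselization along $pT$. If a point, a prime ideal, or a valuation appears as a subscript, as in $\cO^h_{X,x}$ or $K_v^h$, the Henselization is taken there instead. For an integral ring map $S \to T$, we have $T^h \cong T \otimes_S S^h$ (see \cite[Tag 0DYE]{SP}). Pushforward along an integral morphism is exact and commutes with base change (see \cite[VIII, 5.6]{SGA4}).

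Fields of characteristic $\ell$ satisfy \B{\ell} by Artin--Schreier theory. The property \B{\ell} passes to algebraic extensions, since $\cd_\ell$ does not increase in these. If $\Char K \neq \ell$, then \B{\ell} amounts to the vanishing of $H^2(L, \mu_\ell) = \Br(L)[\ell]$ for the fixed field $L$ of an $\ell$-Sylow subgroup of $G_{K_\ell}$ (see \cite[I.\S\S3--4]{Ser02}). Finally, ramification theory gives the following for a Henselian valued field $N$ with residue field $\kappa$:
\begin{equation}\label{tame}
\text{if $\Char \kappa \ne \ell$ and the value group is $\ell$-divisible, then $\cd_\ell(N) = \cd_\ell(\kappa)$,}
\end{equation}
because the inertia group then has order prime to $\ell$.
\end{pp}

\section{Rings with many $p$-power roots}\label{roots}

Fix a prime $p$. The rings that we obtain by extracting roots are neither complete nor normal, and their completions need not be perfectoid. The following class is wide enough to contain them.

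\begin{defn}
A ring $S$ is \emph{rooted} if it is a quotient of a $p$-torsion free ring $P$ whose $p$-adic completion $\widehat P$ is perfectoid.
\end{defn}

By \cite[3.10]{BMS18}, the condition on $\widehat P$ holds if $p = \varpi^p$ for some $\varpi \in P$ and the $p$-power map $P/\varpi \to P/p$ is bijective.

\begin{eg}\label{eg-rooted}
In an algebraically closed field of characteristic $0$, consider a subset that contains $p$, and let $S$ be the subring generated by all the $p$-power roots of its elements. Each generator belongs to a compatible sequence of $p$-power roots in $S$, so $S$ is a quotient of some
\[
P = \bZ[p^{1/p^\infty}][X_i^{1/p^\infty}]_{i \in I},
\]
and hence is rooted. The criterion above is preserved by ind-\'etale extensions of $P$, so the Henselization $S^h_\fs$ at a prime ideal $\fs \ni p$ is rooted as well.
\end{eg}

\begin{pp}[The perfectoid inputs]\label{inputs}
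We use the following results about a perfectoid ring $Q$.
\begin{enumerate}[label={\upshape(P\arabic*)}]
\item\label{P1} If $Q$ is $p$-torsion free, then $H^i(Q\ip, \cF) = 0$ for every \'etale $\bF_p$-sheaf $\cF$ and every $i \ge 2$ \cite[Thm.~11.1]{BS22}.
\item\label{P2} The group $\Pic(Q\ip)$ has no nonzero $p$-torsion \cite[Cor.~9.7]{BS22}.
\item\label{P3} Every $p$-adically complete quotient of $Q$ has an initial map to a perfectoid ring, and this map is surjective \cite[Cor.~7.3, Thm.~7.4]{BS22}.
\item\label{P4} Every finite \'etale $Q\ip$-algebra is of the form $Q'\ip$ with $Q'$ perfectoid. This is part of the almost purity theorem \cite[3.6.21]{KL15}, see also \cite[3.20--3.21]{BMS18}.
\end{enumerate}
\end{pp}

\begin{prop}\label{cd-one}
For a rooted ring $S$, an integral $S$-algebra $T$, and an \'etale $\bF_p$-sheaf $\cF$ on $\Spec(T^h\ip)$, we have
\[
H^i(T^h\ip, \cF) = 0 \quad \text{for} \quad i \ge 2.
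\]
\end{prop}

\begin{proof}
Choose $P \twoheadrightarrow S$ as in the definition. The map $P^h \to T^h$ is integral, so pushing $\cF$ forward reduces us to $T = P$. By the non-Noetherian form of the Fujiwara--Gabber theorem \cite[Thm.~6.11]{BM21}, a torsion sheaf on $\Spec(P^h\ip)$ has the same cohomology as its pullback to $\widehat P\ip$. It remains to apply \ref{P1}.
\end{proof}

In degree $1$ the cohomology does not vanish, but it can be described by functions that exist before Henselization. This is only needed in \S\ref{three}.

\begin{prop}\label{kummer}
Let $S$ be a rooted ring and let $T \neq 0$ be a $p$-torsion free, integral $S$-algebra such that $T^h\ip$ is a quotient of a finite \'etale $S^h\ip$-algebra $E$. Every element of $H^1(T^h\ip, \mu_p)$ is the Kummer class of a nonzero $u \in T\ip$ that becomes a unit in $T^h\ip$.
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{pic}
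\Pic(E)[p] = 0.
\end{equation}
The $p$-adic completion $\widehat S$ is a quotient of a perfectoid ring. Let $\widehat S \twoheadrightarrow Q$ be the map given by \ref{P3} and set $E' := E \otimes_{S^h[1/p]} Q\ip$. By \ref{P4} and \ref{P2}, we have $\Pic(E')[p] = 0$, so it suffices to prove that $\Pic(E) \to \Pic(E')$ is injective.

Every maximal ideal $\fn \subset S^h\ip$ lies in the image of $\Spec(Q\ip)$. Indeed, $p$ is in the Jacobson radical of $S^h$, so the image of $S^h$ in an algebraic closure of $k(\fn)$ lies in a valuation ring of that field in which $p$ is not a unit. We localize this valuation ring at the radical of $(p)$ and complete it $p$-adically. The result is the ring of integers $\cO_C$ of a complete, algebraically closed field $C$ of mixed characteristic. Since $\cO_C$ is perfectoid, $S^h \to \cO_C$ factors through $Q$, and the kernel of $S^h\ip \to C$ contains, hence equals, $\fn$. As $E$ is finite over $S^h\ip$, it follows that every maximal ideal of $E$ lies in the image of $\Spec(E')$. Thus, an element of $E$ is a unit as soon as it becomes one in $E'$.

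Now let $M$ be an invertible $E$-module that is trivialized by $E'$, so that some $s' \in M \otimes_E E'$ and $\sigma' \in M^\vee \otimes_E E'$ satisfy $\sigma'(s') = 1$. These modules and $E'$ are finite projective over the Banach ring $Q\ip$, in which $S^h\ip$ has dense image. Hence $M$ and $M^\vee$ have dense images in their base changes, and $E'^\times$ is open in $E'$. By approximating $s'$ and $\sigma'$, we find $s \in M$ and $\sigma \in M^\vee$ such that $\sigma(s)$ is a unit in $E'$, so also in $E$. Then $s$ generates $M$, and \eqref{pic} follows.

Since $E$ is finite over $S^h\ip$, Proposition~\ref{cd-one} shows that $H^2(E, -)$ vanishes on $\bF_p$-sheaves. We apply this to the extension by zero of $\mu_p$ from the complement of the closed subscheme $\Spec(T^h\ip)$ and find that $H^1(E, \mu_p) \to H^1(T^h\ip, \mu_p)$ is surjective. By \eqref{pic}, every class in the target is then the Kummer class of some $u_0 \in (T^h\ip)^\times$.

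Finally, the elements of $1 + p^3T^h$ are $p$-th powers: we have $(1 + p^2y)^p = 1 + p^3(y + p\,q(y))$ with $q \in \bZ[y]$, and $y + p\,q(y) = a$ is solvable for each $a \in T^h$ because $T^h$ is Henselian along $p$. Since $T/p^n \cong T^h/p^n$ for all $n$, there is a $u \in T\ip$ with $u/u_0 \in 1 + p^3T^h$. Adding a large power of $p$ to $u$ preserves this, so we may take $u \ne 0$.
\end{proof}

\section{Passage to Henselizations}\label{hens}

In this section we prove Theorem~\ref{main-two}. We first treat the Henselizations of $K_\ell$, and then show that in dimension two they detect Brauer classes. In the next statement it is important that roots are extracted only from the elements of $K$, and not from those of $K_v^h$.

\begin{prop}\label{val}
Let $v$ be a valuation of a field $K$ whose residue field $\kappa$ satisfies \B{\ell}. The compositum $N := K_v^h K_\ell \subset \overline K$ has $\cd_\ell(N) \le 1$.
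\end{prop}

\begin{proof}
The field $N$ is Henselian and its residue field is algebraic over $\kappa_\ell$. If $\Gamma$ is the value group of $v$, then that of $N$ lies between $\Gamma[\frac1\ell]$ and $\Gamma \otimes \bQ$, so it is $\ell$-divisible. Thus, \eqref{tame} settles the case $\Char \kappa \ne \ell$. The case $\Char K = \ell$ is clear, so we assume that $\Char K = 0$ and $\ell = p = \Char \kappa$.

Let $V \subset K$ and $W \subset N$ be the valuation rings, and set $\overline W := W/\bigcap_n p^nW$. The coarsening $W\ip$ is a Henselian valuation ring with a $p$-divisible value group, and its residue field $\overline W\ip$ has characteristic $0$. By \eqref{tame} again, $\cd_p(N) = \cd_p(\overline W\ip)$.

Let $S \subset W$ be generated by all the $p$-power roots of the elements of $V$, and let $\fs \subset S$ be the contraction of the maximal ideal of $W$. Since $W$ is Henselian, the inclusion $V_v^h \subset W$ factors through $S^h_\fs$. Moreover, $W$ is the integral closure of $V^h_v$ in $N$. Therefore, $\overline W$ is integral over the rooted ring $S_\fs^h$ (see Example~\ref{eg-rooted}). It is also Henselian along $p$, so Proposition~\ref{cd-one} gives $\cd_p(\overline W\ip) \le 1$.
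\end{proof}

\begin{pp}[The two-dimensional setting]\label{setting}
Let $(A, I)$ be a Henselian pair with $A$ excellent, and let $X$ be an integral, proper $A$-scheme of dimension $2$ with function field $K$. We assume that the closed subscheme $X_0 := X \otimes_A A/I$ does not contain the generic point, so that $\dim X_0 \le 1$.
\end{pp}

For finite $L/K$, the following is a form of the Artin--Grothendieck theorem on the Brauer groups of such $X$, see \cite[III, \S3]{Gro68} and \cite[\S1]{COP02}. We recall the argument in order to make it plain that no torsion has to be excluded and that $A$ need not be local.

\begin{prop}\label{hasse}
In the setting of \S\ref{setting}, for every algebraic extension $L/K$, the map
\[
\textstyle \Br(L) \to \prod_v \Br(L_v^h)
\]
is injective, where $v$ ranges over the valuations of $L$ whose center on $X$ lies in $X_0$.
\end{prop}

\begin{proof}
Let $\alpha$ be in the kernel. We first assume that $L/K$ is finite. By normalizing $X$ in $L$ and resolving the singularities \cite{Lip78}, we may then assume that $L = K$ and that $X$ is regular.

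The class $\alpha$ vanishes over $K_w^h$ for every $w \in X$ of codimension $1$. For $w \in X_0$ this is the assumption. Otherwise, the closure of $w$ meets $X_0$ in a finite set, so it is finite over $A$, because it is proper and $I$ lies in the Jacobson radical. Its normalization is the spectrum of a Dedekind domain that is Henselian along a nonzero ideal, that is, of a Henselian discrete valuation ring. Composing $w$ with this valuation of $k(w)$ gives a valuation $v$ centered in $X_0$ for which $K_w^h$ is Henselian, so $K_w^h$ contains $K_v^h$ and the claim follows. By excision, $\alpha$ extends to each $\cO_{X,w}$. Since $X$ is regular of dimension $2$, it follows that $\alpha$ is the class of an Azumaya algebra $\cA$ on $X$ (see \cite[II, \S2]{Gro68}).

For $x \in X_0$, the order function of the regular local ring $\cO_{X,x}$ is a discrete valuation $v$ centered at $x$ whose residue field is purely transcendental over $k(x)$. The Brauer group of a discrete valuation ring injects into that of its fraction field, so $\cA$ splits over the valuation ring of $K_v^h$, hence over its residue field, hence over $k(x)$. Consequently, $\cA|_{X_0}$ splits Nisnevich locally. Its class then comes from $H^2_{\mathrm{Nis}}(X_0, \bG_m)$, which vanishes because $\dim X_0 \le 1$.

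Thus, $\cA|_{X_0}$ is the endomorphism algebra of a vector bundle. The obstructions to lifting this splitting to the successive $X \otimes_A A/I^{n+1}$ lie in the groups $H^2(X_0, I^n\cO_X/I^{n+1}\cO_X) = 0$. By the existence theorem of formal geometry, $\cA$ splits over $X \otimes_A \widehat A$, where $\widehat A$ is the $I$-adic completion. By Popescu's theorem, $\widehat A$ is a filtered colimit of smooth $A$-algebras, so $\cA$ splits over $X \otimes_A A'$ for a smooth $A$-algebra $A'$ that has an $A/I$-point. This point lifts to an $A$-point because $(A, I)$ is Henselian, and so $\alpha = 0$.

Now let $L/K$ be any algebraic extension. The valuation rings $W \subset L$ in question are those that contain the image of $A$ and satisfy $IW \subset \fm_W$. They form a closed, hence compact, subset $\cV \subset \{0,1\}^L$. For a monic $f \in L[y]$, consider the open subset
\[
\cV_f := \{ W \in \cV \mid f \in W[y],\ f(0) \in \fm_W,\ f'(0) \in W^\times \}.
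\]
By the local structure of \'etale algebras, the Henselization of $L$ at a $W \in \cV$ is a filtered union of fields $L[y]/(f)$ with $f$ irreducible and $W \in \cV_f$. By compactness, there are therefore irreducible $f_1, \dotsc, f_m$ with $\cV = \bigcup_j \cV_{f_j}$ such that each $L[y]/(f_j)$ splits $\alpha$. Choose a finite subextension $L'/K$ that contains the coefficients of the $f_j$ and to which $\alpha$ descends as a class $\alpha'$ that is split by each $L'[y]/(f_j)$. Any valuation of $L'$ centered in $X_0$ extends to $L$, so, by Hensel's lemma, some $f_j$ has a root in the corresponding Henselization of $L'$. This Henselization then splits $\alpha'$. The finite case gives $\alpha' = 0$.
\end{proof}

\begin{thm}\label{two}
In the setting of \S\ref{setting}, suppose that \B{\ell} holds for $k(x)$ for every $x \in X_0$, and for $k(x)(t)$ for every $x \in X_0$ with $\dim \cO_{X,x} = 2$. Then \B{\ell} holds for $K$.
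\end{thm}

\begin{proof}
We may assume that $\Char K \neq \ell$. Let $L$ be algebraic over $K_\ell$ and let $v$ be a valuation of $L$ with center $x \in X_0$. By Abhyankar's inequality, the residue field of $v|_K$ has transcendence degree $\le \dim \cO_{X,x} - 1$ over $k(x)$, so it satisfies \B{\ell}. The field $L_v^h$ is algebraic over $K_v^hK_\ell$, so Proposition~\ref{val} gives $\Br(L_v^h)[\ell] = 0$. By Proposition~\ref{hasse}, also $\Br(L)[\ell] = 0$.
\end{proof}

\begin{pp}[Proof of Theorem~\ref{main-two}]\label{pf-two}
Since $K^\rad$ is algebraic over each $K_\ell$, it suffices to verify \B{\ell} for every $\ell$.

For \ref{two-a}, we show by induction on $i$ that $k_i$ and $k_i(t)$ satisfy \B{\ell}. For $i = 0$ we may assume that $\ell \neq \Char k_0$. Then $k_0(\mu_{\ell^\infty})$ has $\ell$-cohomological dimension $0$, so that of $k_0(\mu_{\ell^\infty})(t)$ is $\le 1$. For $i > 0$, the claim about $k_i$ follows from Proposition~\ref{val}, and the one about $k_i(t)$ from Theorem~\ref{two} applied to the projective line over the valuation ring of $k_i$.

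For \ref{two-b}, we combine \ref{two-a} with Theorem~\ref{two}, taking $X = \Spec A$ and $I$ to be the maximal ideal.

For \ref{two-c}, we take $A = \cO[[t]]$, which is excellent by \cite{Val76}, together with $I = (t)$ and $X = \Spec A$. The closed points of $X_0 = \Spec \cO$ have finite residue fields. The residue field of its generic point is a number field $F$, and $\cd_\ell(F(\mu_{\ell^\infty})) \le 1$ by \cite[II.\S3.3]{Ser02}. \qed
\end{pp}

\section{The residue characteristic in dimension three}\label{three}

For Theorem~\ref{main-three}, we regard $K$ as the function field of a surface of characteristic $0$. Radical covers of this surface are singular, and the first task is to extend classes across their singularities.

\begin{lemma}\label{extend}
Let $X$ be a Noetherian, excellent, normal, integral $\bQ$-scheme of dimension $\le 2$ with function field $K$. Suppose that $k(x)$ and $k(x)(t)$ satisfy \B{p} for every $x \in X$ of codimension $2$. For an algebraic extension $L/K_p$ and the normalization $Y$ of $X$ in $L$, the restriction
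\[
H^2(Y, \mu_p) \to H^2(L, \mu_p)
\]
is surjective.
\end{lemma}

\begin{proof}
Let $\nu\colon \Spec L \to Y$ and $\pi\colon Y \to X$ be the natural maps, and let $\cC$ be the cone of $\mu_p \to R\nu_*\mu_p$. We need to show that every $\alpha \in H^2(L, \mu_p)$ maps to zero in $H^2(Y, \cC) \cong H^2(X, \pi_*\cC)$.

If $\pi(y)$ has codimension $\le 1$, then $\cO_{Y,y}$ is a valuation ring of residue characteristic $0$ with a $p$-divisible value group. By \eqref{tame}, the fraction field of its strict Henselization has $p$-cohomological dimension $0$, so the stalk of $\cC$ at $y$ vanishes. Hence the stalks of $\pi_*\cC$ vanish at the points of codimension $\le 1$. A local section of a cohomology sheaf of $\pi_*\cC$ is then supported at finitely many closed points, so these sheaves are direct sums of skyscraper sheaves, and
\[
\textstyle H^2(X, \pi_*\cC) \cong \bigoplus_{x \text{ of codimension } 2} H^2(\cO^h_{X,x}, \pi_*\cC).
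\]
The component of $\alpha$ at $x$ is the image of its pullback to $L \otimes_K \Frac(\cO^h_{X,x})$. This ring is a filtered colimit of finite products of fields, so it suffices to show that $\Br(N)[p] = 0$ for each of its residue fields $N$.

The field $N$ is algebraic both over $K_p$ and over $\Frac(\cO^h_{X,x})$. Let $v$ be a valuation of $N$ that dominates $\cO^h_{X,x}$. The residue field of $v|_K$ has transcendence degree $\le 1$ over $k(x)$, so it satisfies \B{p}, and Proposition~\ref{val} gives $\Br(N^h_v)[p] = 0$. We conclude by applying Proposition~\ref{hasse} to the spectrum of the excellent, Henselian, local domain $\cO^h_{X,x}$.
\end{proof}

\begin{thm}\label{three-gen}
Let $R$ be a $p$-torsion free ring that is Henselian along $p$ and such that $R\ip$ is a domain with fraction field $F$.
\begin{enumerate}[label={\upshape(\alph*)}]
\item\label{three-a} If $R\ip$ is excellent and normal of dimension $\le 2$, then $F$ satisfies \B{p}.
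\item\label{three-b} If $R\ip$ is a principal ideal domain, possibly a field, then $F(t)$ satisfies \B{p}.
\end{enumerate}
\end{thm}

\begin{proof}
The ring $R\ip$ is a $\bQ$-algebra, so it is excellent also in \ref{three-b}. We will apply Lemma~\ref{extend} to $X = \Spec(R\ip)$ in \ref{three-a} and to $X = \bP^1_{R[1/p]}$ in \ref{three-b}. If $R\ip$ is a field, then $X$ has no points of codimension $2$, so the arguments below apply as they stand. This case, in turn, verifies the assumption of the lemma in general: the residue field of a point of codimension $2$ is finite over $R\ip/\fq$ for some maximal ideal $\fq$, and the theorem applies to $R/(R \cap \fq)$. Thus, we may use Lemma~\ref{extend} freely.

\ref{three-a} Let $L$ be algebraic over $F_p$ and let $T$ be the integral closure of $R$ in $L$. The ring $T$ is Henselian along $p$, and it is integral over the rooted ring generated by the $p$-power roots of the elements of $R$. By Proposition~\ref{cd-one}, we have $H^2(T\ip, \mu_p) = 0$, and then Lemma~\ref{extend} gives $H^2(L, \mu_p) = 0$.

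\ref{three-b} Set $K := F(t)$, let $L$ be the fixed field of a $p$-Sylow subgroup of $G_{K_p}$, and let $\alpha \in H^2(L, \mu_p)$. By Lemma~\ref{extend} and a limit argument, $\alpha$ comes from the normalization $Y'$ of $\bP^1_{R[1/p]}$ in a finite subextension $L'/K$ of $L$. We prove that $\alpha = 0$ in four steps.

\smallskip
\emph{Step 1. The choice of the coordinate.} The ring $B := R\ip[t]$ is a regular unique factorization domain of dimension $\le 2$. Choose a squarefree, nonzero nonunit $g \in B$ such that $Y'$ is \'etale over $B[\frac1g]$. The nonregular locus $\Sigma$ of $\Spec(B/g)$ is a finite set of primes of $B$ of height $2$. The residue fields of these primes are finite over $R\ip$, so some monic $f \in B$ vanishes on $\Sigma$. We replace the coordinate $t$ by $p^Nt$ for a large $N$, which changes neither $B$ nor $Y'$, and we scale $f$ and $g$ by powers of $p$. In this way we arrange that
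\begin{equation}\label{coord}
f, g \in R[t] \qquad \text{and} \qquad f \equiv t^{\deg f} \bmod pR[t].
\end{equation}

\emph{Step 2. A root of $g$.} Let $n = p^am$ with $p \nmid m$ be a common multiple of the ramification indices of $Y'$ above the prime factors of $g$. The finite extensions of $L$ have $p$-power degree, so $g$ has an $m$-th root $z' \in L$. For each $j$, by writing $1 = rm + sp^j$, we see that $z' = g^r(z'^s)^{p^j}$ is a $p^j$-th power in $L$. Since $\mu_{p^\infty} \subset L$, all the $p$-power roots of $z'$ lie in $L$. Let $z$ be a $p^a$-th root of $z'$, so that $z^n = g$.

The ring $B[z] \cong B[Z]/(Z^n - g)$ is regular away from $\Sigma$. Let $B'$ be its integral closure in $L'(z)$. By Abhyankar's lemma, $B'$ is \'etale over $B[z]$ in codimension $1$, so, by the purity of the branch locus,
\begin{equation}\label{etale}
B'[\tfrac1f] \quad \text{is finite \'etale over} \quad B[z][\tfrac1f].
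\end{equation}

\emph{Step 3. A model.} Choose an integer $e$ with $ne \ge \deg g$. Let $S_+$ and $S_-$ be the subrings of $L$ generated by all the $p$-power roots of the elements of
\[
R \cup \{t,\ z\} \qquad \text{and} \qquad R \cup \{t^{-1},\ z/t^e\},
\]
respectively. They are integral over $R[t]$ and $R[t^{-1}]$, respectively, and they have the common localization $S_0 := S_+[t^{-1}] = S_-[t]$. By Example~\ref{eg-rooted}, the rings $S_+$, $S_-$, and $S_0$ are rooted. Let $T_+ \subset L$ be generated by $S_+$ and the integral closure of $R[t]$ in $L'(z)$, and define $T_-$ in the same way from $S_-$ and $R[t^{-1}]$. Then $T_0 := T_+[t^{-1}] = T_-[t]$, and $T_\bullet$ is integral over $S_\bullet$ for $\bullet \in \{+, -, 0\}$. The spectra of $T_+$ and $T_-$ glue to a scheme $\cY$ with an integral morphism to $\bP^1_R$. The map $\Spec L \to Y'$ factors through $\cY\ip$, so $\alpha$ comes from a class
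\[
\beta \in H^2(\cY\ip, \mu_p).
\]
By construction, $T_0^h\ip \cong T_0 \otimes_{S_0} S_0^h\ip$ is a quotient of $B' \otimes_{B[z]} S_0^h\ip$. By \eqref{coord}, the element $f$ is a unit in $S_0^h$, so, by \eqref{etale}, this last ring is finite \'etale over $S_0^h\ip$. Hence Proposition~\ref{kummer} applies to $T_0$.

\smallskip
\emph{Step 4. The Mayer--Vietoris sequence.} For a quasi-compact open $U \subset \cY\ip$, let $j\colon U \to \cY$ be the inclusion and set $U_\bullet := U \times_\cY \Spec(T^h_\bullet)$. By Gabber's affine analogue of proper base change \cite{Gab94}, a torsion sheaf on a ring that is Henselian along $p$ has the same cohomology as its restriction to the reduction modulo $p$. We apply this to $R$, in combination with proper base change for $\bP^1_R$, and also to the $T_\bullet^h$, and obtain
\[
R\Gamma(U, \mu_p) \cong R\Gamma(\cY_{\bF_p}, Rj_*\mu_p) \qquad \text{and} \qquad R\Gamma(U_\bullet, \mu_p) \cong R\Gamma(T_\bullet/p, Rj_*\mu_p).
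\]
The cover of $\cY_{\bF_p}$ by its two affine charts then gives an exact sequence, functorial in $U$,
\begin{equation}\label{MV}
H^1(U_+, \mu_p) \oplus H^1(U_-, \mu_p) \to H^1(U_0, \mu_p) \xrightarrow{\delta} H^2(U, \mu_p) \to H^2(U_+, \mu_p) \oplus H^2(U_-, \mu_p).
\end{equation}
For $U = \cY\ip$, the last term vanishes by Proposition~\ref{cd-one}, so $\beta = \delta(c)$ for some $c \in H^1(T_0^h\ip, \mu_p)$. By Proposition~\ref{kummer}, this $c$ is the Kummer class of a nonzero $u \in T_0\ip$. Now consider \eqref{MV} for $U = \Spec(T_0\ip[\frac1u])$. Since $u$ is a unit on $U$, the restriction of $c$ to $U_0$ extends to $U_+$, and so $\beta|_U = 0$. The map $\Spec L \to \cY$ factors through $U$, so $\alpha = 0$.
\end{proof}

\begin{pp}[Proof of Theorem~\ref{main-three}]\label{pf-three}
We may assume that $\Char K = 0$. Since \B{p} passes to algebraic extensions, we may replace $R$ by a subring over which it is finite and assume that $K$ is $\Frac(R)$ or $\Frac(R)(t)$.

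In the local case, the Cohen structure theorem reduces us to $R = V[[x_1, \dotsc, x_d]]$ with $V$ a complete discrete valuation ring of mixed characteristic and $d + e \le 2$. The ring $R\ip$ is excellent and regular of dimension $d$, and is a principal ideal domain if $d \le 1$, so Theorem~\ref{three-gen} applies.

In the affinoid case, Noether normalization reduces us to a Tate algebra $k\langle x_1, \dotsc, x_d\rangle$ with $d + e \le 2$. It is likewise excellent and regular, and a principal ideal domain if $d \le 1$. We apply Theorem~\ref{three-gen} to the $p$-adically complete ring $\cO_k\langle x_1, \dotsc, x_d\rangle$. \qed
\end{pp}

\begin{rem}\label{limits}
To extend Theorem~\ref{main-three} to other primes or to higher dimension, one would have to treat algebraic surfaces. Indeed, for a discrete valuation $v$ of $K$ whose residue field $\kappa$ has characteristic $\ne \ell$, the residue field of $K_v^hK_\ell$ is $\kappa_\ell$. Thus, by \eqref{tame}, the property \B{\ell} passes from $K$ to $\kappa$. The order valuation of the maximal ideal of $W(k)[[x,y]]$ has residue field $k(s,t)$, and that of the prime $(x,y,z) \subset \bZ_p[[x,y,z]]$ has residue field $\bQ_p(s,t)$.
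\end{rem}

\section{Consequences for Galois groups and torsors}

We now derive the two remaining results of the introduction from Theorem~\ref{main-two} and its proof.

\begin{pp}[Proof of Theorem~\ref{main-free}]\label{pf-free}
We follow the method of \cite{Har09} and \cite{BHH10}. A profinite group of infinite rank $m$ is \emph{semi-free} if each nontrivial finite split embedding problem for it has $m$ independent proper solutions. A closed normal subgroup of a semi-free group with abelian quotient is semi-free \cite[Main Theorem (V)]{BHH10}, and a projective semi-free group is free \cite[Thm.~3.6]{BHH10}.

The absolute Galois group of the function field of a curve over a large field is semi-free, see \cite[\S7]{BHH10} or \cite[Thm.~11.7.1]{Jar11}, and infinite iterated local fields are large. The absolute Galois group of the fraction field of a complete, Noetherian, local domain of dimension $\ge 2$ is semi-free by the main result of \cite{Par10}. Thus, $G_K$ is semi-free in both cases. In the chain
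\[
G_{K^\rad} \subset G_{K(\mu_\infty)} \subset G_K,
\]
each group is normal in the next with abelian quotient, so $G_{K^\rad}$ is semi-free. By Theorem~\ref{main-two}, it has cohomological dimension $\le 1$, that is, it is projective. Hence it is free. \qed
\end{pp}

The next statement is a variant of the $E_8$ case of \cite[Thm.~1.2]{CGP04}, with radical extensions in place of abelian ones. Like that result, it rests on a theorem of Gille \cite[Thm.~11]{Gil01}: over a field of characteristic $0$ and cohomological dimension $\le 2$, a torsor under the split group of type $E_8$ is trivial if it is split by a cyclic extension of degree $2$, $3$, or $5$.

\begin{prop}\label{E8}
Let $K$ be a field of characteristic $0$ with $\cd(K) \le 2$ that satisfies \B{2}, \B{3}, and \B{5}. Then $H^1(K, G) = 1$ for every simple $K$-group $G$ of type $E_8$.
\end{prop}

\begin{proof}
The split group of type $E_8$ is its own automorphism group, so we may assume that $G$ is split. The extension $N := K_2K_3K_5$ of $K$ is Galois, with a prosolvable group whose order involves only the primes $2$, $3$, and $5$. Hence each of its finite Galois subextensions is a tower of cyclic extensions of these degrees. By Gille's theorem and descending induction along such a tower, it suffices to show that $H^1(N, G) = 1$.

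By Steinberg's theorem \cite[11.1]{Ste65}, each class in $H^1(N, G)$ comes from $H^1(N, T)$ for some maximal $N$-torus $T \subset G$. The group $H^1(N, T)$ is killed by the order $2^{14} \cdot 3^5 \cdot 5^2 \cdot 7$ of the Weyl group. For $\ell \le 5$, it is $\ell$-divisible because $H^2(N, T[\ell]) = 0$, so its $\ell$-primary part vanishes. For the $7$-primary part, we may pass to an extension of degree prime to $7$ and assume that the Galois group acts on the character lattice through a $7$-Sylow subgroup of the Weyl group. After conjugation, this subgroup lies in the Weyl group $S_9$ of a root subsystem $A_8$, whose root lattice has index $3$. The character lattice tensored with $\bZ_{(7)}$ is then a direct summand of the permutation module $\bZ_{(7)}^9$, so the $7$-primary part vanishes by Hilbert's Theorem 90.
\end{proof}

\begin{pp}[Proof of Theorem~\ref{main-E8}]\label{pf-E8}
By \S\ref{pf-two}, the field $K$ satisfies \B{\ell} for every $\ell$. It also has $\cd(K) \le 2$. For function fields of curves this follows from \cite[II.\S3.3 and \S4.2]{Ser02}. In the local case it follows from \cite[XV, 1.2.4]{ILO14} away from $p$ and from \cite[Thm.~6.1]{GO08} at $p$. Thus, Proposition~\ref{E8} applies. \qed
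\end{pp}

\end{document}
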